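# Kernel EDMD computes the Ruelle–Pollicott resonances of hyperbolic attractors from one trajectory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that extended dynamic mode decomposition (EDMD) with a Gaussian kernel and ridge regularisation, applied to one typical trajectory, recovers the Ruelle–Pollicott resonances of every smooth mixing hyperbolic attractor with one-dimensional stable bundle. This includes all such attractors on surfaces, whose invariant measures are typically singular. The eigenvalues converge with the correct multiplicities, without spectral pollution, and at a polynomial rate in the length of the trajectory. The same holds in every dimension for volume-preserving Anosov maps and for expanding maps. With smoothly distributed nodes it holds for all mixing Anosov maps.

## 1. Introduction

### Previous results

For a mixing system the Koopman operator f ↦ f∘T has no nontrivial eigenvalues in L², yet EDMD returns stable eigenvalues inside the unit disc. These are expected to be the Ruelle–Pollicott resonances. To my knowledge, convergence has been proved only for analytic expanding maps in dimension one.

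- Slipantschuk, Bandtlow and Just [2, 3] treat circle maps with equidistant nodes. They also give numerical evidence for an Anosov map sampled on a lattice [2].
- Akindji, Slipantschuk, Bandtlow and Just [1] treat strongly expanding interval maps, with a number of nodes exponential in the size of the dictionary.
- Wormell [4] treats circle maps with an analytic sampling density and infinitely many data. She names two open directions: the irregular sampling measures typical of chaotic dynamics, and the dependence of the sampling error on the dictionary size.

Other results concern strong operator convergence [6], sampling errors [5, 7], or residual methods for the spectrum on a prescribed Hilbert space [8, 9, 10]. The convergent discretisations of Anosov maps in [11, 12] integrate a known map against Lebesgue measure.

This paper treats invertible dissipative dynamics, singular sampling measures and finite trajectories together, and does not assume analyticity.

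### Setting

Let Σ ⊂ ℝᵈ be a C^∞ embedded submanifold, possibly an open set, and let T: Σ → Σ be C^∞. The compact set Λ is of one of two kinds.

- Λ is a topologically mixing hyperbolic attractor, near which T is a diffeomorphism, with splitting Eᵘ ⊕ Eˢ and dim Eᵘ ≥ 1. The Anosov case is Λ = Σ.
- Λ = Σ is connected and T is uniformly expanding. We then put Eᵘ = TΣ.

The probability measure μ is the SRB measure. When T is Anosov we also allow any μ with a smooth positive density. The **resonances** are the nonzero poles of the meromorphic continuations of

$$\sum_{n\ge0}z^{-n-1}\int (f\circ T^n)\,\bar g\,d\mu,\qquad f,g\in C^\infty .$$

Their multiplicities are defined in §2.

We assume that hyperbolicity is visible in one step: for some ν < 1 and all x ∈ Λ,

$$|DT\,v|\ge \nu^{-1}|v|\ \ (v\in E^u_x),\qquad \operatorname{dist}(DT\,v,E^u_{Tx})\le\nu|v|\ \ (v\in T_x\Sigma).\tag{H}$$

This restricts only the coordinates. **It always holds in the delay coordinates (x, Tx, …, T^{τ−1}x) for large τ** (§7.3).

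Given nodes x₁, …, x_M, a bandwidth h and a ridge parameter ε, kernel EDMD [13, 14] computes the eigenvalues of

$$\mathbf K=(G+M\varepsilon I)^{-1}G',\qquad G_{ij}=k(x_i,x_j),\quad G'_{ij}=k(Tx_i,x_j),\quad k(x,y)=e^{-|x-y|^2/4h^2}.$$

An eigenvector (αⱼ) defines the eigenfunction Σⱼ αⱼ k(·, xⱼ).

### Results

**Theorem 1 (one trajectory).** *Let μ be the SRB measure. Assume (H) and one of the following:*

- *(a) dim Eˢ = 1;*
- *(b) T is Anosov and preserves a smooth volume;*
- *(c) T is expanding.*

*Let r ∈ (0,1) not be the modulus of a resonance. Then there are p₀, γ > 0 such that the following holds for Lebesgue-almost every x in the basin of Λ and every p ≥ p₀. Put*

$$x_i=T^ix,\qquad \varepsilon=M^{-1/20},\qquad h=\varepsilon^{1/p}.$$

*For all large M, the eigenvalues zⱼ of* **K** *in {|z| > r} and the resonances λⱼ in {|z| > r}, both counted with algebraic multiplicity, are in a bijection with*

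$$|z_j-\lambda_j|\le M^{-\gamma}.$$

*For a simple resonance, the suitably normalised eigenfunctions u_M satisfy that u_M μ converges in distributions to the resonant state. If p = p_M → ∞ sufficiently slowly, these conclusions hold for all such r simultaneously.*

Case (a) contains all Anosov diffeomorphisms of the two-torus, whose SRB measures are generically singular. It also contains fractal attractors such as Plykin's.

**Theorem 2 (smooth sampling).** *Let T be a mixing Anosov diffeomorphism in any dimension satisfying (H), and let μ have a smooth positive density. If the nodes are independent with law μ, the conclusions of Theorem 1 hold almost surely.*

Both theorems follow from the deterministic Theorem 3 below. When dim Eˢ ≥ 2 and the SRB measure is singular, Theorem 3 requires two geometric conditions that I do not claim in general. The exponents are not optimised. The question in [1] about the sharp number of nodes for monomial dictionaries is not addressed.

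### Idea of the proof

With infinite data, EDMD is the Koopman operator followed by a regression operator S. For singular μ we have no useful formula for S, but we prove two facts about it.

1. S preserves smoothness along unstable leaves (§4).
2. The regression error is almost orthogonal to every function that is smooth along unstable leaves (§5).

The error therefore never returns to large scales, and high powers of the EDMD operator are given by true correlation functions. This escape to high frequencies is the picture of Faure, Roy and Sjöstrand [20].

## 2. Preliminaries and the general theorem

Write ⟨·,·⟩ and ‖·‖ for the inner product and norm of L²(μ). Let 𝒟 be the space of restrictions to Λ of functions in C_c^∞(ℝᵈ). For f ∈ 𝒟, let |f|_q be the infimum of the C^q norms of its extensions. Put Kf = f∘T. Both K and its L²(μ)-adjoint K\* preserve 𝒟 and are bounded for each |·|_q.

### Two standard facts

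**(F1) Resonance expansion.** For arbitrarily small r₀ > 0 there are integers q and s, an s×s matrix Φ whose eigenvalues have modulus greater than r₀, and |·|_q-bounded linear maps V, W: 𝒟 → ℂˢ such that

$$|\langle K^nf,g\rangle-(\Phi^nVf,Wg)|\le Cr_0^n|f|_q|g|_q\qquad(n\ge0).\tag{1}$$

See [15, Theorem 1.2] for SRB measures of attractors, [16] for smooth μ, and [17] for expanding maps.

We take s minimal. The eigenvalues of Φ are then the resonances in {|z| > r₀}, and their algebraic multiplicities are by definition those of the resonances. An eigenvector v of Φ gives the resonant state g ↦ (v, Wg).

The maps V and W are onto. Indeed, by minimality the vectors ΦʲVf span ℂˢ, and so do the vectors (Φ\*)ʲWg. Hence a vector v with (Φⁿv, Wg) = O(r₀ⁿ) for every g is zero. Taking v = VKf − ΦVf gives VK = ΦV, so V is onto. The argument for W is symmetric.

**(F2) Calculus along unstable leaves** (see [18, 19]). Let P(x) be the orthogonal projection of ℝᵈ onto Eᵘₓ. It is α-Hölder on Λ for some α ∈ (0,1]. Define vector fields X_a = P e_a for 1 ≤ a ≤ d, and write X_I = X_{a₁}⋯X_{a_k} for a word I = a₁…a_k.

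Let C_u^∞ be the space of Borel functions g on Λ that are smooth along unstable leaves, with every X_I g bounded. The entries of P lie in C_u^∞. The conditional densities of μ on unstable plaques are uniformly smooth and positive. Hence there are real functions div X_a ∈ C_u^∞ such that

$$\langle X_af,g\rangle+\langle f,X_ag\rangle=-\langle f,(\operatorname{div}X_a)g\rangle\qquad(f,g\in C_u^\infty).\tag{2}$$

### The general theorem

We call μ **doubling** if 0 < μ(B(x,2ρ)) ≤ Cμ(B(x,ρ)) for all x ∈ Λ and ρ > 0. Then μ(B(x,ρ)) is bounded below by a constant times a power of ρ, for ρ ≤ 1.

For x ∈ Λ, let φₓ parametrise Σ near x as a graph over TₓΣ ≅ ℝ^{d′}, with φₓ(0) = x. We call Λ **thick** if there are ϑ ∈ (0,1) and C₀ > 1 such that

$$\sup_{t\text{ real},\,|t|\le\rho}|f(t)|\le\Big(\sup_{|t|<C_0\rho,\ \varphi_x(t)\in\Lambda}|f(t)|\Big)^{\vartheta}\Big(\sup_{|z|<C_0\rho}|f(z)|\Big)^{1-\vartheta}\tag{3}$$

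for all x ∈ Λ, all uniformly small ρ, and all bounded holomorphic f on {z ∈ ℂ^{d′}: |z| < C₀ρ}. If Λ = Σ, this holds trivially.

Let H be the reproducing kernel Hilbert space of k on ℝᵈ, and let μ_M be the empirical measure of the nodes. Define the sampling error

$$\Delta=\sup_{\|u\|_H,\|v\|_H\le1}\max\big\{|(\mu_M-\mu)(u\bar v)|,\ |(\mu_M-\mu)((u\circ T)\bar v)|\big\}.$$

**Theorem 3.** *Assume (H), that μ is doubling and that Λ is thick. Let r ∈ (0,1) not be the modulus of a resonance. There are p₀, γ > 0, and for each p ≥ p₀ there is h₀ > 0, with the following property. If*

$$h<h_0,\qquad \varepsilon=h^p,\qquad \Delta\le\varepsilon^4,$$

*then the eigenvalues of* **K** *and the resonances in {|z| > r} are in a bijection, counting multiplicities, with |zⱼ − λⱼ| ≤ ε^γ. For a simple resonance with Φ-eigenvector v, a suitably normalised eigenfunction u satisfies ⟨u,g⟩ = (v,Wg) + O(ε^γ) for every g ∈ 𝒟.*

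### Conventions

In §§3–6 we have ε = hᵖ, with p fixed and h small. The dependence of constants on p matters.

- Unnumbered constants C are independent of h but may depend on p.
- Positive exponents c, c₁, c′ are independent of both h and p.
- **a ⪅ b** means a ≤ C h^{−C′} b, where **C′ is independent of p**.
- O(h^∞) means O(hʲ) for every j.

Thus a quantity that is ⪅ ε^c is at most ε^{c/2} once p is large and h is small.

If μ is not invariant, we divide K, **K**, Φ, r and r₀ by ‖K‖ ≥ 1. So we may assume ‖K‖ = 1.

### The regression operator

Put m(ξ) = exp(h²|ξ|²). The Fourier transform of k(·,0) is k̂ = (4π)^{d/2}hᵈ/m, and ‖v‖²_H = (2π)^{−d}∫|v̂|²/k̂. Elements of H are entire, and Cauchy–Schwarz gives

$$\|\nabla^jv\|_\infty\le C_jh^{-j}\|v\|_H,\qquad |v(z)|\le e^{|\operatorname{Im}z|^2/2h^2}\|v\|_H .\tag{4}$$

Let J: H → L²(μ) be restriction. Give H the equivalent inner product

$$Q(u,v)=\langle Ju,Jv\rangle+\varepsilon\langle u,v\rangle_H ,$$

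and let J† be the adjoint of J with respect to Q. Then J†g is the ridge regression of g. Define

$$S=JJ^\dagger,\qquad A=J^\dagger KJ .$$

The operator S is a self-adjoint contraction of L²(μ) with 0 ≤ S ≤ 1. The operator A is a contraction of (H,Q); it is EDMD with infinite data. From the definitions,

$$\langle Jv,(1-S)g\rangle=\varepsilon\langle v,J^\dagger g\rangle_H,\qquad |\langle Jv,(1-S)g\rangle|\le\varepsilon^{1/2}\|v\|_H\|g\|.\tag{5}$$

We fix the scales

$$\ell=h^{1/(2d+8)},\quad\kappa=\frac{\alpha}{4d+16},\quad\Omega=h^{-1-\kappa},\quad\omega=h^{-1+\kappa},\quad L=\log\frac1\varepsilon,\quad N=\frac{\sqrt L}{h}.$$

They satisfy ω = Ωℓ^α and ℓ^{−d−4} ≤ ω ≤ h^κN.

## 3. Estimates near the attractor

Fix compactly supported smooth vector fields Z₁, …, Z_d on ℝᵈ which, on Σ near Λ, are the orthogonal projections of e₁, …, e_d onto TΣ. Write Zⁱ for any product of i of them. Part (i) of the next lemma is a Bernstein inequality of the type known for doubling weights [21].

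**Lemma 4.** *There are δ, c > 0, independent of p, such that every v ∈ H with ‖v‖_Q ≤ 1 satisfies:*

- *(i) ‖JZⁱv‖ ≤ CᵢΩⁱ for each i;*
- *(ii) |Jv|_q ⪅ 1 for each fixed q;*
- *(iii) |v(y)| ⪅ ε^{−1/2+c} whenever y ∈ Σ and dist(y,Λ) ≤ δh√L.*

*Proof.* Let x ∈ Λ and let f be a polynomial of degree at most j on ℝ^{d′}. On {|z| ≤ 2C₀ρ}, both |f| and ρ|∇f| are at most Cⱼ sup_{|t|≤ρ}|f|. By (3) there is therefore a point t₀ with |t₀| < C₀ρ and φₓ(t₀) ∈ Λ such that sup_{|t|≤ρ}|f| ≤ C|f(t₀)|. Moreover |f| ≥ |f(t₀)|/2 within distance ρ/C of t₀. Doubling gives

$$\mu(B(x,\rho))\sup_{|t|\le\rho}|f|^2\le C\int_{B(x,C\rho)}|f\circ\varphi_x^{-1}|^2d\mu .$$

The same bound holds with ρⁱ∇ⁱf on the left.

Take ρ = 1/Ω, and let f be the Taylor polynomial of v∘φₓ of degree j. By (4), the remainder and its scaled derivatives ρⁱ∇ⁱ, for i ≤ j, are O(h^{κj})‖v‖_H. For j large this is at most Cε^{1/2}‖v‖_H ≤ C. Hence

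$$\mu(B(x,\rho))\,\rho^{2i}\sup_{\Sigma\cap B(x,\rho)}|Z^iv|^2\le C\int_{B(x,C\rho)}(|v|^2+1)\,d\mu.\tag{6}$$

Summing (6) over a maximal ρ-separated subset of Λ proves (i).

By (6) and the lower bound on the measure of balls, the C^q norm of v on the ρ-neighbourhood of Λ in Σ is ⪅ 1. Multiplying by a cutoff at scale ρ and extending off Σ proves (ii).

For (iii), take ρ = δh√L. Let φ̃ be a Taylor polynomial of φₓ of so high a degree that, by (4), |v∘φₓ − v∘φ̃| ≤ 1 on the real ball of radius C₀ρ. On the complex ball of that radius, |Im φ̃| ≤ 2C₀ρ for small h. So (4) gives

$$|v\circ\tilde\varphi|\le\varepsilon^{-1/2-2C_0^2\delta^2}$$

there. At real points t with φₓ(t) ∈ Λ, part (ii) gives |v∘φ̃| ⪅ 1. Choose δ with 2C₀²δ² = ϑ/4, and apply (3) to v∘φ̃. This proves (iii) with c = ϑ/4. ∎

## 4. Regression preserves smoothness along unstable leaves

For g ∈ C_u^∞ put

$$[g]_k=\Big(\sum_{|I|=k}\|X_Ig\|^2\Big)^{1/2}.$$

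**Proposition 5.** *For every k ≥ 0 and g ∈ C_u^∞,*

$$[Sg]_k\le[g]_k+C_k\sum_{j<k}\omega^{k-j}[g]_j .$$

Two features are essential: the leading constant is 1, and ω is smaller than 1/h by a power of h.

*Proof.* We differentiate the normal equation of the regression along smoothed versions of the fields X_a.

**Step 1: smoothed fields.** Extend the entries P_{ab} to compactly supported α-Hölder functions on ℝᵈ. Mollify them at scale ℓ to obtain P̃_{ab}, and put Y⁰_a = Σ_b P̃_{ab}Z_b. On Λ we have X_a = Σ_b P_{ab}Z_b and

$$|X_I(P_{ab}-\tilde P_{ab})|\le C\ell^{\alpha-|I|}.$$

Let Y_a be the real vector field obtained by smoothly truncating the Fourier transforms of the coefficients of Y⁰_a to |ζ| ≤ ℓ⁻². These transforms are O((1+ℓ|ζ|)^{−j}) for every j. So they have L¹ norm O(ℓ^{−d}), and the coefficients of Y_a − Y⁰_a are O(h^∞) with all their derivatives.

Put Ω₀ = h⁻¹log(1/h). Call v ∈ H *band-limited* if v̂ is supported in a ball |ξ| ≤ CΩ₀. On such a ball,

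$$m(\xi+\zeta)\le 2m(\xi)\quad\text{for }|\zeta|\le C\ell^{-2}.\tag{7}$$

Thus Y_a preserves band-limited functions, and ‖Y_av‖_H ≤ Ch⁻²‖v‖_H for such v.

**Step 2: commutators with restriction.** Call an operator *negligible* if it is a finite sum of terms fJD, where D is a fixed ambient partial derivative of any order and every X_I f is O(h^∞). Let ℛⱼ consist of the finite sums of negligible operators and of operators

$$fJZ^i,\qquad\text{where } |X_If|\le C_I\,\ell^{-|I|}\omega^j\Omega^{-i}\ \text{ for all }I .$$

The number of terms and their orders do not depend on h. By Lemma 4(i) and (4),

$$\|Rv\|\le C\omega^j\|v\|_Q\qquad(R\in\mathcal R_j).\tag{8}$$

Define ad_a R = X_aR − RY_a. We claim that ad_a ℛⱼ ⊂ ℛ_{j+1}. Negligible operators stay negligible. Modulo these,

$$\operatorname{ad}_a(fJZ^i)=(X_af)JZ^i+\sum_bf\,(P_{ab}-\tilde P_{ab})JZ_bZ^i+fJ[Y_a^0,Z^i].$$

The first term lies in ℛ_{j+1} because ℓ⁻¹ ≤ ω. The second does because ℓ^α = ω/Ω. On Σ near Λ, the commutator in the third term is a sum of terms f′Z^{i′} with i′ ≤ i and |∇ⁿf′| ≤ Cℓ^{−(i−i′+1)−n}. Since ℓ^{−(i−i′+1)} ≤ ωΩ^{i−i′}, this term also lies in ℛ_{j+1}. The claim follows. In particular ad_I J ∈ ℛ_{|I|}.

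**Step 3: derivatives of forms.** For a sesquilinear form F, define

$$(\operatorname{ad}_aF)(w,v)=-F(Y_aw,v)-F(w,Y_av).$$

When the first argument ranges over C_u^∞, we use X_a in the first slot. Put B(g,v) = ⟨g,Jv⟩. We claim that, for band-limited w and v,

$$|(\operatorname{ad}_IB)(g,v)|\le C\omega^{|I|}\|g\|\,\|v\|_Q,\qquad|(\operatorname{ad}_IQ)(w,v)|\le C\omega^{|I|}\|w\|_Q\|v\|_Q.\tag{9}$$

Write R⁺ = ad_a R + (div X_a)R. By (2), ad_a acts on forms by

$$\langle g,Rv\rangle\mapsto\langle g,R^+v\rangle,\qquad\langle R'w,Rv\rangle\mapsto\langle(\operatorname{ad}_aR')w,Rv\rangle+\langle R'w,R^+v\rangle .$$

Step 2 and (8) now give (9) for B and for the part ⟨Jw,Jv⟩ of Q.

It remains to treat ⟨w,v⟩_H. This is a scalar multiple of the L²(ℝᵈ) form of the Fourier multiplier m(D). If Y_a = y·∇, then ad_a sends the form of an operator Θ to the form of

$$w\mapsto\operatorname{div}(y\,\Theta w)-\Theta(y\cdot\nabla w).$$

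Decompose y into plane waves y₀e^{iζ·x} with |ζ| ≤ ℓ⁻². One such wave sends e^{iη·x}m₁(D) to e^{i(η+ζ)·x}m₂(D), where

$$m_2(\xi)=i\,y_0\cdot\xi\,\big(m_1(\xi)-m_1(\xi+\zeta)\big)+i\,y_0\cdot(\eta+\zeta)\,m_1(\xi).$$

Say that m₁ has *size t* if |∇ʲm₁| ≤ Cⱼ t (h²Ω₀)ʲ m for all j, on every ball |ξ| ≤ CΩ₀. The symbol m has size 1. If m₁ has size t and |η| ≤ Cℓ⁻², then the mean value theorem and (7) show that m₂ has size t|y₀|ℓ⁻²log²(1/h).

By (7), a symbol of size t contributes a form bounded by Ct‖w‖_H‖v‖_H. After integration in ζ, each ad_a therefore costs a factor at most Cℓ^{−d−2}log²(1/h) ≤ Cω. This proves (9).

**Step 4: the normal equation.** Let u = J†g, so that Q(u,v) = B(g,v) for all v ∈ H. The identity in (5) says that εu is the convolution of k(·,0) with the measure ((1−S)g)μ. Hence |û| ≤ ε⁻¹‖g‖k̂.

Let u′ be the Fourier truncation of u to |ξ| ≤ Ω₀. Then ‖u − u′‖_H = O(h^∞)‖g‖, and so

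$$Q(u',v)=B(g,v)+O(h^\infty)\|g\|\,\|v\|_H .$$

Repeatedly replace the band-limited function v by −Y_av. This gives, with sums over subwords I′ of I,

$$\sum_{I'\subset I}(\operatorname{ad}_{I\setminus I'}Q)(Y_{I'}u',v)=\sum_{I'\subset I}(\operatorname{ad}_{I\setminus I'}B)(X_{I'}g,v)+O(h^\infty)\|g\|\,\|v\|_H .$$

Take v = Y_I u′ and use (9). For |I| = k ≥ 1 we get

$$\|Y_Iu'\|_Q\le\|X_Ig\|+C\sum_{I'\subsetneq I}\omega^{k-|I'|}\big(\|X_{I'}g\|+\|Y_{I'}u'\|_Q\big).$$

Since ‖u′‖_Q ≤ 2‖g‖, induction on k gives

$$\|Y_Iu'\|_Q\le\|X_Ig\|+C\sum_{j<k}\omega^{k-j}[g]_j .$$

Finally, X_I J = Σ_{I′⊂I}(ad_{I∖I′}J)Y_{I′}, whose leading term is JY_I. By (8) and ‖J‖ ≤ 1, the last bound also holds for ‖X_I Ju′‖. By (4), replacing Ju′ by Ju = Sg costs O(h^∞)‖g‖. Minkowski's inequality over the words I finishes the proof. ∎

Call a family of functions g ∈ C_u^∞ **slow** if [g]_k ≤ C_kω^k for every k, uniformly in the family and in h. Every fixed g ∈ 𝒟 is slow. Put

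$$n_0=1+\lceil\log h/\log\nu\rceil ,$$

which does not depend on p.

**Corollary 6.** *If g is slow, so are Sg and the functions (K\*)ⁿg, uniformly in n. The functions (K\*S)^{n₀}g with ‖g‖ ≤ 1 are slow.*

*Proof.* The function K\*g is a finite sum of smooth weights times compositions of g with local inverse branches of T. By the chain rule, the first half of (H), and ‖K\*‖ = 1,

$$[K^*g]_k\le\nu^k[g]_k+C_k\sum_{j<k}[g]_j .$$

Let gₙ be either (K\*)ⁿg₀ or (K\*S)ⁿg₀, and put a_k(n) = ω^{−k}[gₙ]_k. Using Proposition 5 in the second case, we have

$$a_k(n+1)\le\nu^ka_k(n)+C_k\sum_{j<k}a_j(n).$$

Suppose that a_k(0) ≤ C_kt^k for some t ≥ 1. Then a_k(n) ≤ C_k(1+νⁿt)^k, by induction on k. The inductive step uses

$$\sum_{i<n}\nu^{k(n-1-i)}(1+\nu^it)^{k-1}\le\nu^{-k}(1+\nu^nt)^{k-1}\sum_{i<n}\nu^{n-i}.$$

Taking t = 1 gives the assertion about (K\*)ⁿg. The assertion about Sg is Proposition 5.

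If ‖g‖ ≤ 1, Lemma 4(i) gives [K\*Sg]_k ≤ C_kΩ^k. So we may take g₀ = K\*Sg and t = 1/h. Since ν^{n₀−1}t ≤ 1, the last assertion follows. ∎

## 5. The regression error does not return

**Proposition 7.** *There is c ∈ (0,1/2], independent of p, such that for all slow g and all u ∈ H with ‖u‖_Q ≤ 1,*

$$|\langle KJu,(1-S)g\rangle|\lessapprox\varepsilon^c .$$

*Proof.* Put g′ = (1−S)g, which is slow. Near Λ, extend T to the ambient space by F = T∘π, where π is the nearest-point projection onto Σ. Put C₁ = 2 sup‖DF‖ + 1, and fix σ ≥ 1 with

$$\beta:=\nu^2+2C_1^2/\sigma^2<1 .$$

**Step 1: localisation to the attractor.** Let δ₁ = δ/(2 Lip F), with δ from Lemma 4. Let χ be the indicator function of {dist(·,Λ) ≤ δ₁h√L}, convolved with the Gaussian density of covariance σ²h²I. Then

$$0\le\chi\le1,\qquad|\hat\chi(\zeta)|\le Ce^{-\sigma^2h^2|\zeta|^2/2}.$$

Gaussian tail bounds give 1 − χ ≤ Cε^c on Λ, and χ ≤ Cε^c at distance more than 2δ₁h√L from Λ. Within that distance, Lemma 4(iii) applies to u∘F. Everywhere we have |u| ≤ ε^{−1/2}. So for some c₁ ∈ (0,1/2],

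$$\|(1-\chi)KJu\|\le C\varepsilon^{c_1},\qquad|\chi\cdot(u\circ F)|\lessapprox\varepsilon^{-1/2+c_1}.$$

Let u♭ and χ♭ be the Fourier truncations of u and χ to the ball of radius 3N. Since m = ε⁻⁹ on the boundary of this ball,

$$|\chi^\flat\cdot(u^\flat\circ F)-\chi\cdot(u\circ F)|\lessapprox\varepsilon^3 .$$

Define θ ∈ (0,1) by σ²θ² = (1−β)c₁, and put R = 3 sup‖DF‖ + 4. Cover Λ by finitely many balls O, with centres x₀ ∈ Λ, so small that

$$\|DF-D_0\|\le\theta/6\ \text{ on }O,\qquad\|P-P_0\|\le\theta/(2R)\ \text{ on }O\cap\Lambda ,$$

where D₀ = DF(x₀) and P₀ = P(x₀). The cover does not depend on h or p.

By a partition of unity, it suffices to prove |⟨w,g′⟩| ⪅ ε^c for

$$w=\psi\,\chi^\flat\cdot(u^\flat\circ F),\qquad\psi\in C_c^\infty(O).$$

We already know that

$$|\hat w(\xi)|\lessapprox\varepsilon^{-1/2+c_1}.\tag{10}$$

Choose ψ′ ∈ C_c^∞(O) equal to 1 on supp ψ. Then

$$\langle w,g'\rangle=(2\pi)^{-d}\int\hat w(\xi)\,\mathcal I(\xi)\,d\xi,\qquad\mathcal I(\xi)=\int\psi'(x)e^{i\xi\cdot x}\,\overline{g'(x)}\,d\mu(x),\tag{11}$$

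where |𝓘| ≤ C, and

$$\hat w(\xi)=(2\pi)^{-2d}\iint_{|\eta|,|\zeta|\le3N}\hat u(\eta)\hat\chi(\zeta)\Big[\int\psi(x)e^{i(\eta\cdot F(x)+(\zeta-\xi)\cdot x)}dx\Big]d\eta\,d\zeta.\tag{12}$$

Put t = |D₀ᵀη + ζ − ξ|. If t ≥ θN, the phase in (12) has gradient at least t/2 and higher derivatives O(t). The bracket is then O(t^{−j}) for every j.

We split the integral (11) into three regions.

**Step 2: the region |ξ| > RN.** Here t ≥ |ξ|/R ≥ θN throughout (12). This region contributes O(h^∞).

**Step 3: the region |ξ| ≤ RN, |P₀ξ| > θN.** On O ∩ Λ we have |Pξ| ≥ θN/2, and

$$e^{i\xi\cdot x}=\sum_a\frac{-i\xi_a}{|P(x)\xi|^2}\,X_ae^{i\xi\cdot x}.$$

The coefficients and all their leafwise derivatives are O(1/N). Integrate by parts j times using (2). Since g′ is slow, |𝓘(ξ)| ≤ Cⱼ(ω/N)ʲ ≤ Cⱼh^{κj}. This region also contributes O(h^∞).

**Step 4: the region |ξ| ≤ RN, |P₀ξ| ≤ θN.** Up to O(h^∞), we may replace ψ′ by its Fourier truncation to frequencies at most h^{−1/2}. The resulting test function in 𝓘(ξ) has H-norm at most Ch^{−d/2}m(ξ)^{1/2}. So (5) gives

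$$|\mathcal I(\xi)|\lessapprox\varepsilon^{1/2}m(\xi)^{1/2}.\tag{13}$$

Next we bound ŵ. Write η = η₀ + η₁, with η₁ ∈ Eᵘ(Tx₀) and η₀ orthogonal to this space. By (H) and the invariance of Eᵘ,

$$|D_0^T\eta_0|\le\nu|\eta_0|,\qquad P_0D_0^T\eta_0=0,\qquad|P_0D_0^T\eta_1|\ge|\eta_1| .$$

On the part of (12) where t ≤ θN, it follows that |η₁| ≤ |ζ| + 2θN. Hence

$$|\xi|\le\nu|\eta|+C_1|\zeta|+C_1\theta N .$$

By Cauchy–Schwarz, |ξ|² ≤ β(|η|² + σ²|ζ|² + σ²θ²N²). Therefore

$$|\hat u(\eta)\hat\chi(\zeta)|\le C\,|\hat u(\eta)|\,m(\eta)^{1/2}\,\varepsilon^{-\sigma^2\theta^2/2}\,m(\xi)^{-1/(2\beta)} .$$

Integrate in η and ζ, using ‖u‖_H ≤ ε^{−1/2}. The part t > θN is O(h^∞), and it can be absorbed because m(ξ) ≤ ε^{−R²}. We obtain

$$|\hat w(\xi)|\lessapprox\varepsilon^{-1/2-\sigma^2\theta^2/2}\,m(\xi)^{-1/(2\beta)}.\tag{14}$$

Take the geometric mean of (14) and (10), with weights β and 1−β. By the choice of θ,

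$$|\hat w(\xi)|\lessapprox\varepsilon^{-1/2+\sigma^2\theta^2/2}\,m(\xi)^{-1/2}.$$

Together with (13), this shows that the region contributes ⪅ ε^{σ²θ²/2} to (11). The exponent is independent of p. ∎

Since JA = SKJ, we have the telescoping identity

$$JA^n-K^nJ=\sum_{j<n}K^j(S-1)KJA^{n-1-j}.$$

The operator A is a contraction, and (K\*)ʲg is slow uniformly in j when g is slow. Proposition 7 therefore gives the central estimate

$$\boxed{\ |\langle JA^nu-K^nJu,\ g\rangle|\lessapprox n\,\varepsilon^c\qquad(\|u\|_Q\le1,\ g\text{ slow},\ n\ge0).\ }\tag{15}$$

## 6. Proof of Theorem 3

Operator norms on H refer to Q unless stated otherwise. Choose r₀ < r in (F1).

**Step 1: the empirical operator.** Define operators on H by

$$\langle\widehat{\mathcal C}u,v\rangle_H=\mu_M(u\bar v),\qquad\langle\widehat{\mathcal Z}u,v\rangle_H=\mu_M((Ku)\bar v),\qquad\hat A=(\widehat{\mathcal C}+\varepsilon)^{-1}\widehat{\mathcal Z}.$$

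The same formulas with μ in place of μ_M give A.

Let Eα = Σⱼαⱼk(·,xⱼ) and E′u = ((Ku)(xᵢ))ᵢ. Then

$$\hat A=E(G+M\varepsilon I)^{-1}E',\qquad\mathbf K=(G+M\varepsilon I)^{-1}E'E .$$

So Â has finite rank and has the same nonzero eigenvalues as **K**, with multiplicities. The map E identifies the eigenvectors.

By the resolvent identity, Â − A has H-operator norm at most 2ε⁻²Δ ≤ 2ε². Since ε‖u‖²_H ≤ ‖u‖²_Q ≤ 2‖u‖²_H, we get ‖Â − A‖ ≤ 3ε^{3/2}. Hence ‖Â‖ ≤ 2 and

$$\|\hat A^j-A^j\|\le6j\varepsilon^{3/2}\qquad(j\le1/\varepsilon).\tag{16}$$

**Step 2: finite-rank approximation of the powers.** Put n₁ = n₀ + 1 and Γ = (K\*S)^{n₀}K\*J. Then

$$Q(A^{j+n_1}u,v)=\langle JA^ju,\Gamma v\rangle .$$

Let u and v have Q-norm at most 1. By Corollary 6, Γv is slow. Also Γv = K\*Jv′ for some v′ with ‖v′‖_Q ≤ 1. So Lemma 4(ii) gives |Γv|_q ⪅ 1 and |Ju|_q ⪅ 1. By (15) and (1),

$$|Q(A^{j+n_1}u,v)-(\Phi^jVJu,W\Gamma v)|\lessapprox r_0^j+j\varepsilon^c .$$

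Define U = (WΓ)\*: ℂˢ → H and V′ = Φ^{−n₁}VJ: H → ℂˢ. Since n₁ = O(log(1/h)) independently of p, the quantities ‖U‖, ‖V′‖, r₀^{−n₁} and ‖Φʲ‖ for j ≤ n₁ are all ⪅ 1.

Let n = ⌈cL/log(1/r₀)⌉, so that r₀ⁿ is comparable to ε^c and n ⪅ 1. Using (16), we conclude that

$$\mathcal E_j:=\hat A^j-U\Phi^jV'\quad\text{satisfies}\quad\|\mathcal E_j\|\lessapprox r_0^j\qquad(0\le j\le n+s).\tag{17}$$

For j < n₁ this follows directly from the bounds just listed.

**Step 3: no spurious eigenvalues.** Fix r₁ ∈ (r₀,r) smaller than the modulus of every eigenvalue of Φ. Then (r₀/r₁)ⁿ ≤ ε^{c′} for some c′ > 0 independent of p. For r₁ ≤ |z| ≤ 3 with z ∉ spec Φ, put

$$\mathcal G(z)=\sum_{j<n}z^{-j-1}\mathcal E_j+U(z-\Phi)^{-1}V'=\sum_{j<n}z^{-j-1}\hat A^j+z^{-n}U\Phi^n(z-\Phi)^{-1}V' .$$

By Cayley–Hamilton, (z−Φ)⁻¹ = Σ_{i<s}bᵢ(z)Φⁱ with |bᵢ(z)| ≤ C/|det(z−Φ)|. Also (ÂU − UΦ)ΦʲV′ = ℰ_{j+1} − Âℰⱼ. Multiplying out,

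$$(z-\hat A)\mathcal G(z)=1-z^{-n}\mathcal E_n-z^{-n}\sum_{i<s}b_i(z)\big(\mathcal E_{n+i+1}-\hat A\mathcal E_{n+i}\big).$$

So (17) gives

$$\|(z-\hat A)\mathcal G(z)-1\|\lessapprox\frac{\varepsilon^{c'}}{|\det(z-\Phi)|}.\tag{18}$$

Take p large and then h small. If |det(z−Φ)| ≥ ε^{c′/2}, the left side of (18) is less than 1/2. Then z − Â is onto, and hence invertible because Â has finite rank. Consequently, every eigenvalue of Â of modulus at least r₁ lies within ε^{c′/(2s)} of spec Φ.

**Step 4: multiplicities.** Let λ ∈ spec Φ, with spectral projection Π. Let Π̂ be the Riesz projection of Â for a small fixed circle around λ. On this circle ‖𝒢(z)‖ ⪅ 1, so (18) gives ‖(z−Â)⁻¹ − 𝒢(z)‖ ⪅ ε^{c′}. Integrating the first formula for 𝒢, we obtain

$$\|\hat\Pi-U\Pi V'\|\lessapprox\varepsilon^{c'}.\tag{19}$$

For p large and h small, the left side is less than 1. Then UΠV′ is injective on the range of Π̂, so rank Π̂ ≤ rank Π.

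For the reverse inequality, fix f, g ∈ 𝒟. Apply (5) to the Fourier truncation, at frequency 1/h, of a smooth compactly supported extension of f. This gives ‖Sf − f‖ ⪅ ε^{1/2}. By (15), (16) and (1),

$$|\langle J\hat A^jJ^\dagger f,g\rangle-(\Phi^jVf,Wg)|\lessapprox r_0^j\qquad(j\le n+s).$$

The matrix ΠΦ⁻ⁿ is a polynomial in Φ and has norm O(r₁⁻ⁿ). So Π = Σ_{i<s}aᵢΦ^{n+i} with |aᵢ| ≤ Cr₁⁻ⁿ. By (17) and (19), ‖Π̂ − Σᵢ aᵢÂ^{n+i}‖ ⪅ ε^{c′}. Therefore

$$|\langle J\hat\Pi J^\dagger f,g\rangle-(\Pi Vf,Wg)|\lessapprox\varepsilon^{c'}.\tag{20}$$

Since V and W are onto, we can choose finitely many f and g for which the numbers (ΠVf,Wg) form an identity matrix of size rank Π. By (20), rank Π̂ ≥ rank Π for p large and h small.

The multiplicities therefore agree. No resonance has modulus r, so Step 3 gives the required bijection with γ = c′/(2s).

If λ is simple with eigenvector v, choose f with ΠVf = v. By (20), u = Π̂J†f is the required eigenfunction. ∎

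## 7. Proofs of Theorems 1 and 2

### 7.1 Doubling and thickness

In Theorem 2, and in cases (b) and (c) of Theorem 1, we have Λ = Σ and μ has a smooth positive density. Both conditions are then immediate. Case (a) is the following proposition.

**Proposition 8.** *If dim Eˢ = 1, the SRB measure is doubling and Λ is thick.*

*Proof.* For x ∈ Λ put

$$s_n(x)=\big\|DT^n|_{E^s(T^{-n}x)}\big\|,\qquad j_n(x)=\big|\det DT^n|_{E^u(T^{-n}x)}\big|^{-1}.$$

Ratios of consecutive terms of either sequence are bounded above and below, and s_{n+i}/sₙ → 0 uniformly as i → ∞. We use the following classical facts [18].

- Λ contains its unstable leaves and has local product structure.
- For each small radius δ₀, the set {z ∈ Λ: |T⁻ⁱz − T⁻ⁱx| ≤ δ₀ for 0 ≤ i ≤ n} has measure comparable to jₙ(x). This is the Gibbs property.
- By bounded distortion in dimension one, Tⁿ scales distances on Wˢ_loc(T⁻ⁿx) by sₙ(x), up to a bounded factor.

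*Doubling.* Let τₓ(ρ) be the measure of the union of the unstable plaques, of a fixed small size, through the points of Λ ∩ Wˢ_ρ(x). Suppose ρ is small and comparable to sₙ(x). By local product structure and bounded distortion, this union lies between two of the Gibbs sets above, of fixed radii and of lengths n + O(1). Thus τₓ(ρ) is comparable to jₙ(x), and so τₓ(2ρ) ≤ Cτₓ(ρ).

The plaques are uniformly transverse to Wˢ(x) and carry densities bounded above and below. Hence

$$C^{-1}\rho^{d'-1}\tau_x(\rho/2)\le\mu(B(x,\rho))\le C\rho^{d'-1}\tau_x(C\rho).$$

Doubling follows for small ρ, and for the remaining ρ by compactness.

*Stable slices are uniformly perfect.* No x ∈ Λ is isolated in Λ ∩ Wˢ_loc(x). Otherwise a neighbourhood of x in Λ would lie in one unstable plaque. Its backward images would shrink to diameter zero, contradicting mixing.

By compactness and local product structure, each Wˢ_loc(x) therefore contains a point of Λ at distance at least 1/C from x. Apply this at T⁻ⁿx and push forward by Tⁿ. We find that, for every x ∈ Λ and every small ρ,

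$$\text{there is } y\in\Lambda\cap W^s_{\rm loc}(x)\ \text{ with }\ \rho/C\le|x-y|\le\rho.\tag{21}$$

*Thickness.* Use coordinates (t′,t″) ∈ ℝ^{d′−1} × ℝ for φₓ in which Eᵘₓ = {t″ = 0}. In a uniformly small neighbourhood of x, the unstable plaques are graphs over t′ with arbitrarily small slope. Fix |t′| ≤ ρ and put

$$\mathcal S=\{t'':\varphi_x(t',t'')\in\Lambda\}.$$

The plaque through x gives a point of 𝒮 in [−ρ,ρ].

Given a point of 𝒮 near 0, apply (21) there and slide y along its plaque to the line over t′. Since Eˢ is uniformly transverse to the plaques, this gives another point of 𝒮 at a comparable distance. This works at every small scale.

Splitting each point into two at each of a geometric sequence of scales produces a probability measure 𝔪 on 𝒮 ∩ [−2ρ,2ρ] that gives mass at most Ct^c to every disc of radius tρ. (This is the usual capacity bound for uniformly perfect sets [22].) Let 𝒰 be the Green potential of 𝔪 in the disc |z| < 4ρ. Then 𝒰 ≤ C everywhere and 𝒰 ≥ 1/C on [−ρ,ρ], for a uniform C > 1.

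Take C₀ = 6, and let M₁ ≤ M₂ be the two suprema on the right of (3). By a limiting argument we may assume M₁ > 0. The function

$$\log|f(t',z)|-\log M_2+C^{-1}\mathcal U(z)\log(M_2/M_1)$$

is subharmonic off supp 𝔪. Its upper limits on supp 𝔪 and on |z| = 4ρ are nonpositive. The maximum principle gives (3) with ϑ = C⁻². ∎

### 7.2 The sampling error

Let the nodes be a μ-distributed trajectory, or independent with law μ. Put

$$D_M^2=\int_{\mathbb R^d}|(\mu_M-\mu)(e^{i\xi\cdot x})|^2(1+|\xi|)^{-d-3}\,d\xi .$$

By exponential decay of correlations for Lipschitz functions [17, 18], or by independence, the squared modulus in the integrand has expectation at most C(1+|ξ|)²/M. Thus 𝔼D²_M ≤ C/M.

Chebyshev's inequality and Borel–Cantelli give D_{j⁴} ≤ 1/j for all large j, almost surely. Between j⁴ and (j+1)⁴ the empirical measure changes by O(1/j) in total variation. Hence D_M = O(M^{−1/4}) almost surely.

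Extend the test functions in the definition of Δ off Σ using F and a fixed cutoff near Λ. By (4), their Sobolev norms of order d+2 are O(h^{−d−2}). Therefore

$$\Delta\le Ch^{-d-2}M^{-1/4},\tag{22}$$

where C depends on the sample but not on h or M.

Moving the initial point along its stable manifold changes the empirical averages by O(1/(hM)), so (22) persists. By absolute continuity of the stable foliation, (22) holds for Lebesgue-almost every initial point in the basin. For expanding maps, μ is already equivalent to Lebesgue measure.

With ε = M^{−1/20} and p ≥ 2d+4, the bound (22) gives Δ ≤ Cε^{9/2}. So Δ ≤ ε⁴ for all large M, uniformly in p. Theorem 3 now gives Theorems 1 and 2 for fixed p.

For the simultaneous statement, choose admissible radii r⁽ᵏ⁾ ↓ 0. The thresholds and constants of Theorem 3 are deterministic. Let the integer p_M increase to infinity so slowly that, for every k ≤ p_M with p₀(r⁽ᵏ⁾) ≤ p_M, the threshold h₀(p_M, r⁽ᵏ⁾) is met and the constants are absorbed by a small power of ε. Then the conclusions hold eventually for each r⁽ᵏ⁾, and hence for every admissible r. ∎

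### 7.3 Delay coordinates satisfy (H)

The embedding x ↦ (x, Tx, …, T^{τ−1}x) induces the norm

$$|v|_\tau^2=\sum_{j<\tau}|DT^jv|^2,\qquad\text{for which}\qquad|DT\,v|_\tau^2-|v|_\tau^2=|DT^\tau v|^2-|v|^2 .$$

For large τ this difference is positive on Eᵘ∖{0}.

Now let v = vˢ + vᵘ be nonzero and orthogonal to Eᵘ in the new metric, and let ν₀ < 1 be a hyperbolicity rate. Then

$$|v^u|_\tau^2=-\sum_{j<\tau}DT^jv^s\cdot DT^jv^u\le C\sum_{j<\tau}\nu_0^{\,j}|v|\;\nu_0^{\,\tau-j}|v^u|_\tau .$$

So |vᵘ|_τ ≤ Cτν₀^τ|v|. It follows that |DT^τv| ≤ Cτν₀^τ|v| < |v| for large τ.

Thus DT strictly expands Eᵘ and strictly contracts its orthogonal complement in the new metric. Compactness of Λ gives (H). ∎
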